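# Segre mappings and transversality of holomorphic mappings between hypersurfaces of the same signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is proved that a holomorphic mapping of a smooth Levi nondegenerate hypersurface into a hyperquadric of the same positive signature is either CR transversal at every point or totally degenerate, with no restriction on the codimension. For an arbitrary real-analytic target of the same signature, a mapping which is not transversal at a point must take its values in a single Segre variety. Examples show that such a mapping need not be totally degenerate. This settles the transversality conjecture of Baouendi and Huang: it holds for hyperquadric targets and for finite mappings, and fails in general.

## §0. Introduction

This paper concerns holomorphic mappings $H$ which send a real hypersurface $M\subset\mathbb C^N$ into a real hypersurface $M'\subset \mathbb C^{N'}$. If $\rho$ and $\rho'$ are smooth defining functions for $M$ and $M'$, then $\rho'\circ H=a\rho$ for a smooth function $a$. The mapping is *CR transversal* at $p\in M$ if $a(p)\ne0$. It is *totally degenerate* at $p$ if it sends a full neighborhood of $p$ in $\mathbb C^N$ into $M'$.

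The *signature* of a Levi nondegenerate hypersurface is the smaller of the numbers of positive and of negative eigenvalues of its Levi form. The model of signature $\ell$, for $2\ell\le N'-1$, is the hyperquadric
$$
\mathbb H^{N'}_\ell=\{(z',w')\in\mathbb C^{N'-1}\times\mathbb C:\ \operatorname{Im}w'=\langle z',z'\rangle_\ell\},\qquad \langle z',z'\rangle_\ell=-\sum_{j\le \ell}|z_j'|^2+\sum_{j>\ell}|z'_j|^2 .
$$
Our first result is the following.

**Theorem 1.** *Let $M\subset \mathbb C^N$ be a smooth Levi nondegenerate hypersurface of signature $\ell>0$, and $U$ a connected open neighborhood of $M$. Let $H:U\to\mathbb C^{N'}$ be holomorphic, with $H(M)\subset\mathbb H^{N'}_\ell$. Then either $H$ is CR transversal, and hence a local embedding, at every point of $M$, or $H(U)\subset \mathbb H^{N'}_\ell$.*

Baouendi and Huang [BH] conjectured that the same alternative holds for any two connected real-analytic Levi nondegenerate hypersurfaces of equal positive signature (see also [HZ2], [HZ3]). The next two theorems describe what happens for such targets. The *Segre variety* of a real-analytic hypersurface $M'$ at $p'$ is the complex hypersurface $\{Z':\rho'(Z',\bar p')=0\}$.

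**Theorem 2.** *Let $M\subset\mathbb C^N$ and $M'\subset\mathbb C^{N'}$ be Levi nondegenerate hypersurfaces of the same signature $\ell>0$, with $M$ smooth and $M'$ real-analytic. Let $H$ be a germ at $p\in M$ of a holomorphic mapping sending $M$ into $M'$. Then either $H$ is CR transversal at $p$, or $H$ sends a neighborhood of $p$ into the Segre variety of $M'$ at $H(p)$. If $H$ is finite at $p$, then it is CR transversal at $p$.*

**Theorem 3.** *For all $\ell\ge1$ and $N'>N\ge 2\ell+1$, there are connected real-algebraic Levi nondegenerate hypersurfaces $M\subset\mathbb C^N$ and $M'\subset \mathbb C^{N'}$ of signature $\ell$, and a quadratic mapping sending $M$ into $M'$, which at some point of $M$ is neither CR transversal nor totally degenerate.*

The failure is governed by the curvature of the target. By [CM], a real-analytic Levi nondegenerate hypersurface of signature $\ell$ can be written near any of its points as
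$$
\operatorname{Im}w'=\langle z',z'\rangle_\ell+\sum_{i,j\ge2}\varphi_{ij}(z',\bar z',\operatorname{Re}w'),\tag{0.1}
$$
where $\varphi_{ij}$ has degree $i$ in $z'$ and degree $j$ in $\bar z'$. Put $s(z')=\varphi_{22}(z',\bar z',0)$. In Chern–Moser normal form this quartic represents the Chern–Moser–Weyl tensor. A vector $v\neq0$ is *null* if $\langle v,v\rangle_\ell=0$.

**Theorem 4.** *Let $M'\subset\mathbb C^{N'}$ be given by* (0.1), *with $\ell>0$.*

(i) *Suppose that $s(v)>0$ for every null vector $v$. Then every germ of a holomorphic mapping $(M,p)\to(M',0)$, where $M$ is smooth and Levi nondegenerate of signature $\ell$, is CR transversal or totally degenerate at $p$.*

(ii) *Suppose that $s(v)<0$ for some null vector $v$, and that $N'\ge2\ell+2$. Then there are a real-analytic Levi nondegenerate hypersurface $M\subset\mathbb C^{N'-1}$ of signature $\ell$ and a germ $(M,p)\to(M',0)$ which is neither CR transversal nor totally degenerate at $p$.*

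The positive statements above come from a result on formal mappings (Theorem 2.1). There the hypersurfaces may be Levi degenerate, and the only hypothesis is a count of Levi eigenvalues at one point. Combined with a theorem of Lamel and Mir [LM], it also gives the following.

**Corollary 5.** *Let $M$ and $M'$ be real-analytic Levi nondegenerate hypersurfaces of the same signature $\ell>0$ through the origin in $\mathbb C^N$ and $\mathbb C^{N'}$. A formal mapping which sends $M$ into $M'$, and does not send $(\mathbb C^N,0)$ into the Segre variety of $M'$ at $0$, is convergent.*

We turn to earlier work. For strictly pseudoconvex hypersurfaces, transversality of nonconstant mappings follows from the classical Hopf lemma. For $N=N'$, general criteria were obtained by Baouendi and Rothschild [BR1], [BR2], and by Ebenfelt and Rothschild [ER]. For $N'>N$, Baouendi and Huang [BH] proved Theorem 1 when $M$ is itself a hyperquadric. Baouendi, Ebenfelt and Rothschild [BER3] gave conditions for transversality on a dense open subset of $M$. Ebenfelt and Son [ES] obtained transversality at a given point under rank conditions on $H$ and bounds on $N'-N$.

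For a general source and a hyperquadric target, Huang and Zhang treated non-umbilical points when $N'=N+1$ in [HZ2], and the range $N'-N<(N-1)/2$ in [HZ3]. The closest result known to us is that of Huang and Zhu [HZh], who proved Theorem 1 for $N'-N<N-1$. The sign of the Chern–Moser–Weyl tensor on null vectors was used as an obstruction to embeddings by Huang and Zhang [HZ1].

Our starting point is the method of Baouendi, Ebenfelt and Rothschild in [BER1]. One passes to formal hypersurfaces and reads the mapping equation along Segre mappings. Their generic rank then turns information on a thin set into an identity on the whole space. In [BER1] the Segre mappings issue from a point. Here they issue from a curve in a fiber of $H$, and they show that $H$ is finite unless its image lies in a Segre variety. For $N=N'$ a statement of this kind is in [BR1]; it is used in [BER1, §7].

Finiteness allows us to replace the formal mapping equation by an inequality for polynomials. The new ingredient is a Hopf lemma for that inequality (Theorem 2.3). It involves only the transversal component of $H$ and the $\ell$ components in the negative directions, which is why $N'$ plays no role.

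Definitions and the Segre mappings are given in §1. The general results are stated in §2, together with examples, one of which proves Theorem 3. The Hopf lemma is proved in §3, and the remaining proofs occupy §§4–6.

## §1. Preliminaries and basic definitions

### §1.1. Formal hypersurfaces and mappings

We write $\sim$ for equality of formal power series. If $h$ is a series, $\bar h$ is obtained by conjugating its coefficients. A *formal hypersurface* $M$ through $0$ in $\mathbb C^N$ is given by a series $\rho\in\mathbb C[\![Z,\zeta]\!]$, determined up to a real unit, such that
$$\rho(0)=0,\qquad \partial_Z\rho(0)\ne0,\qquad \rho(Z,\zeta)\sim\bar\rho(\zeta,Z).$$
Its *Levi form* $\mathcal L$ is the Hermitian form $\sum\rho_{Z_i\zeta_j}(0)\xi_i\bar\xi_j$ on the kernel of $\partial_Z\rho(0)$.

A formal mapping $H:(\mathbb C^N,0)\to(\mathbb C^{N'},0)$ *sends $M$ into $M'$* if
$$
\rho'(H(Z),\bar H(\zeta))\sim a(Z,\zeta)\rho(Z,\zeta)\tag{1.1.1}
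$$
for some series $a$, which is then real. Such a mapping is called

- *CR transversal* if $a(0)\ne0$;
- *transversally flat* if $\rho'(H(Z),0)\sim0$;
- *finite* if its components generate an ideal of finite codimension in $\mathbb C[\![Z]\!]$.

Smooth hypersurfaces and holomorphic mappings between them give rise to formal ones by taking Taylor series. If $M'$ is real-analytic and $H$ is holomorphic, transversal flatness means that $H$ takes its values in the Segre variety of $M'$ at $0$.

Differentiation of (1.1.1) at the origin gives
$$
\partial_{Z'}\rho'(0)\circ dH(0)=a(0)\,\partial_Z\rho(0),\qquad dH(0)^*\mathcal L'=a(0)\,\mathcal L.\tag{1.1.2}
$$
In particular, if $\mathcal L$ is nondegenerate and $H$ is CR transversal, then $dH(0)$ is injective.

We shall quote two facts about formal series.

**Lemma 1.1.3** ([BER1, Lemma 3.32]). *If a formal mapping $H$ is not finite, there is a formal curve $\gamma:(\mathbb C,0)\to(\mathbb C^N,0)$ with $\gamma\not\sim0$ and $H\circ\gamma\sim0$.*

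**Lemma 1.1.4** ([BER2, Proposition 5.3.5]). *Let $v:(\mathbb C^N,0)\to(\mathbb C^N,0)$ be a formal mapping whose Jacobian determinant is not the zero series. If $h\in\mathbb C[\![Z]\!]$ and $h\circ v\sim0$, then $h\sim0$.*

### §1.2. Normal coordinates and Segre mappings along a curve

Put $n=N-1$. By [BER2, Chapter IV], there are formal *normal coordinates* $Z=(z,w)\in\mathbb C^n\times\mathbb C$, $\zeta=(\chi,\tau)$, in which $\rho$ is a unit times $w-Q(z,\chi,\tau)$, where
$$
Q(0,\chi,\tau)\sim Q(z,0,\tau)\sim\tau.\tag{1.2.1}
$$
After a linear change of $z$, we have $Q=\tau+2i\sum\epsilon_jz_j\chi_j+O(3)$, with $\epsilon_j\in\{0,1,-1\}$. We may then take
$$
\rho(Z,\bar Z)=-\operatorname{Im}w+\sum_{j=1}^n\epsilon_j|z_j|^2+O(3).\tag{1.2.2}
$$
Replacing $w$ by $-w$ changes the signs of all the $\epsilon_j$.

We use primes for the same objects on $M'$, and write $H=(F,G)$ in normal coordinates $(z',w')$. By (1.1.2) and (1.2.1), $H$ is CR transversal exactly when $dG(0)\ne0$, and transversally flat exactly when $G\sim0$. Equation (1.1.1) gives
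$$
G(z,Q(z,\zeta))\sim Q'\big(F(z,Q(z,\zeta)),\bar H(\zeta)\big).\tag{1.2.3}
$$

For a formal curve $\gamma:(\mathbb C,0)\to(\mathbb C^N,0)$, we define the *Segre mapping along $\gamma$* by
$$
v_\gamma(z,t)=\big(z,Q(z,\bar\gamma(t))\big).\tag{1.2.4}
$$
If $\gamma$ lies in $\{w=0\}$, this is a restriction of the second Segre mapping of [BER1].

**Proposition 1.2.5.** *If $M$ is Levi nondegenerate and $\gamma\not\sim0$, then the Jacobian determinant of $v_\gamma$ is not the zero series.*

*Proof.* The determinant is the $t$-derivative of $Q(z,\bar\gamma(t))$. Suppose that it vanishes. Then $Q(z,\bar\gamma(t))\sim Q(z,0,0)\sim0$.

Write $\gamma=(\alpha,\beta)$. Setting $z=0$ and using (1.2.1), we get $\beta\sim0$. Differentiating in $z$ at $z=0$, we then get $Q_z(0,\bar\alpha(t),0)\sim0$. The formal mapping $\chi\mapsto Q_z(0,\chi,0)$ fixes the origin, and it is invertible because no $\epsilon_j$ is zero. Hence $\alpha\sim0$, contrary to the assumption on $\gamma$. ∎

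## §2. Statement of further results; Examples

For an integer $k\geq 0$, consider the following condition on a pair of formal hypersurfaces $M\subset\mathbb C^N$ and $M'\subset\mathbb C^{N'}$, where $N\ge2$.

$(*)_k$ *The Levi form of $M$ has at least $k$ positive and at least $k$ negative eigenvalues. The Levi form of $M'$ has at least $N'-1-k$ nonzero eigenvalues of one and the same sign.*

Two Levi nondegenerate hypersurfaces of signature $\ell$ satisfy $(*)_\ell$. Our main result is the following.

**Theorem 2.1.** *Assume that $M$ and $M'$ satisfy $(*)_k$ for some $k\ge1$. Then every formal mapping sending $M$ into $M'$ is either CR transversal or transversally flat.*

The Segre mappings will reduce this to the case of finite mappings.

**Theorem 2.2.** *Assume that $M$ and $M'$ satisfy $(*)_k$ for some $k\ge0$. Then every finite formal mapping sending $M$ into $M'$ is CR transversal.*

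Theorem 2.2 in turn rests on the following statement, in which there is no target hypersurface.

**Theorem 2.3.** *Let $M$ be a real hypersurface of class $C^2$ through the origin in $\mathbb C^N$, $N\ge2$. Assume that its Levi form at $0$ has at least $k$ positive and at least $k$ negative eigenvalues. Let $f_1,\dots,f_k,g$ be holomorphic functions near $0$, vanishing at $0$, such that*
$$
u:=\operatorname{Im}g+|f_1|^2+\dots+|f_k|^2>0\quad\text{on }M\setminus\{0\}\text{ near }0.\tag{2.4}
$$
*Then $dg(0)\neq0$.*

The first example below proves Theorem 3. The second shows that neither half of $(*)_k$ can be weakened when $k=1$.

**Example 2.5.** Let $\ell\ge1$ and $N'>N\ge2\ell+1$. Define $M\subset\mathbb C^N$ by $\rho=0$ and $M'\subset\mathbb C^{N'}$ by $\rho'=0$, where
$$
\rho=\langle Z,Z\rangle_\ell-1,\qquad \rho'=-\operatorname{Im}w'+\langle z',z'\rangle_\ell-|z_1'|^4 .
$$
Both hypersurfaces are connected. The Levi form of $M$ has $\ell$ negative and $N-1-\ell$ positive eigenvalues. That of $M'$ is diagonal, with entries $-1-4|z'_1|^2$, then $-1$ repeated $\ell-1$ times, and then $+1$ repeated $N'-1-\ell$ times. So both are Levi nondegenerate of signature $\ell$ at every point. The mapping
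$$
H(Z)=(Z_1,\,Z_1Z_2,\dots,Z_1Z_N,\,0,\dots,0)
$$
satisfies $\rho'\circ H=|Z_1|^2\rho$. It is therefore nowhere totally degenerate. At the points of $M\cap\{Z_1=0\}$ it is not CR transversal, and it is not an immersion. In agreement with Theorem 2, its image lies in the Segre variety $\{w'=0\}$.

**Example 2.6.** On $\mathbb H^3_1$ we have $\operatorname{Re}w^2=|w|^2-2(|z_2|^2-|z_1|^2)^2$. Hence
$$
H(z_1,z_2,w)=(\sqrt2\,z_1^2,\ \sqrt2\,z_2^2,\ 2z_1z_2,\ w,\ iw^2)
$$
sends $\mathbb H^3_1$ into $\mathbb H^5_2$. This mapping is finite, and at $0$ it is neither CR transversal nor transversally flat. The same is true of $(z,w)\mapsto(\sqrt2\,z^2,w,iw^2)$, which sends $\{\operatorname{Im}w=|z|^2\}\subset\mathbb C^2$ into $\mathbb H^3_1$.

## §3. A Hopf lemma

This section is devoted to the proof of Theorem 2.3, and we assume its hypotheses throughout. Since $N\ge2$ and $N-1\ge2k$, we have $N\ge k+2$.

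Fix a defining function $\rho$ for $M$. The *sides* of $M$ are the sets $\{\rho<0\}$ and $\{\rho>0\}$. By a *curve* we mean a nonconstant holomorphic germ $\gamma:(\mathbb C,0)\to(\mathbb C^N,0)$. Its *order* is the integer $m$ for which $\gamma(t)=vt^m+O(t^{m+1})$ with $v\ne0$. Every germ at $0$ of an analytic set of positive dimension contains a curve.

The plan is to show that the inequality $u\ge0$ spreads from $M$ to one of its sides. We then test it on a curve in $\{f=0\}$ which enters that side in a wide sector.

**Lemma 3.1.** *For each side $D$ of $M$ there is a complex linear subspace $S\subset\mathbb C^N$ of dimension $k+1$ with the following property. If $\gamma$ is a curve of order $m$ in $S$, there is an interval $I$ of length greater than $\pi/(2m)$ such that, for each $\theta\in I$, we have $\gamma(re^{i\theta})\in D$ for all sufficiently small $r>0$.*

*Proof.* The hypotheses are unchanged when $\rho$ is replaced by $-\rho$, so we may assume that $D=\{\rho<0\}$. In suitable linear coordinates $(z,w)$, Taylor's formula reads
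$$
\rho=-\operatorname{Im}\omega(Z)+h(Z)+o(|Z|^2),
$$
where $\omega=w+O(|Z|^2)$ is a holomorphic polynomial and $h$ is a Hermitian form. Choose a $k$-dimensional subspace $S_0\subset\{w=0\}$ on which $h$ is negative definite. Let $S$ be the sum of $S_0$ and the $w$-axis.

Let $\gamma(t)=vt^m+\cdots$ be a curve of order $m$ in $S$, and let $j\le\infty$ be the order of vanishing of $\omega\circ\gamma$.

Suppose first that $j<2m$. Then, for some $b\neq0$,
$$\rho(\gamma(re^{i\theta}))=r^j\big(-\operatorname{Im}(be^{ij\theta})+o(1)\big).$$
We take for $I$ an open interval of length $\pi/j$ on which $\operatorname{Im}(be^{ij\theta})>0$.

Suppose now that $j\ge2m$. Since $j>m$, the $w$-component of $v$ vanishes. Thus $v\in S_0$ and $h(v)<0$. For some $b\in\mathbb C$, possibly zero,
$$
\rho(\gamma(re^{i\theta}))=r^{2m}\big(-\operatorname{Im}(be^{2im\theta})+h(v)+o(1)\big).
$$
The function $-\operatorname{Im}(be^{2im\theta})+h(v)$ is negative on some closed interval of length $\pi/(2m)$. By continuity it is negative on a slightly longer one. ∎

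Write $f=(f_1,\dots,f_k)$, and let $X$ be the germ at $0$ of $\{f=0,\ g=0\}$. By (2.4),
$$
X\cap M=\{0\}.\tag{3.2}
$$

**Lemma 3.3.** *The germ $X$ has pure dimension $N-k-1$.*

*Proof.* Every irreducible component of $X$ has dimension at least $N-k-1$. Suppose that a component $X_1$ has dimension at least $N-k$.

Let $D$ be either side of $M$, and let $S$ be given by Lemma 3.1. Then $\dim (X_1\cap S)\ge(N-k)+(k+1)-N=1$. So $X_1\cap S$ contains a curve, and $X_1$ meets $D$ arbitrarily close to $0$. Thus $X_1$ meets both sides.

On the other hand, $X_1$ is irreducible, so it has arbitrarily small representatives which remain connected when $0$ is removed. By (3.2), $\rho$ has constant sign on such a punctured representative. This is a contradiction. ∎

**Proposition 3.4.** *There is a side $D$ of $M$ such that, near the origin, $u\ge0$ on $D$ and $X\cap D=\emptyset$.*

*Proof.* By Lemma 3.3, there are linear forms $\lambda_1,\dots,\lambda_{N-k-1}$ such that
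$$\Pi=(f,g,\lambda_1,\dots,\lambda_{N-k-1}):(\mathbb C^N,0)\to(\mathbb C^N,0)$$
is finite. At least one linear form occurs, because $N\ge k+2$. Write $\Pi=(y,\sigma)$, where $\sigma$ is the last component.

By the local theory of finite mappings (see [Ch, Chapter 1]), there is a neighborhood $U_0$ of $0$ which $\Pi$ maps properly onto a polydisc centered at $0$, as an open branched covering with $\Pi^{-1}(0)=\{0\}$. We take $U_0$ so small that $\rho$ is defined and (2.4) holds in $U_0$.

Fix a small $\delta>0$, and put
$$\Delta=\{|\sigma|<2\delta\},\qquad A=\{\delta<|\sigma|<2\delta\}.$$
The set $\Pi(M\cap U_0)$ is closed in the polydisc. By (2.4) it does not meet the compact set $\{0\}\times\bar A$. Hence there is a polydisc $P\subset\mathbb C^{N-1}$, centered at $0$, such that
$$
M\cap\Pi^{-1}(P\times A)=\emptyset .\tag{3.5}
$$
Let $U=\Pi^{-1}(P\times\Delta)$. Each component of $U$ is mapped onto $P\times\Delta$ and therefore contains $0$. So $U$ is connected.

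The function $u$ depends only on $y$; namely, $u=\operatorname{Im}y_{k+1}+|y_1|^2+\dots+|y_k|^2$. Let $O\subset P$ be the nonempty open set on which this expression is negative. Since $u\ge0$ on $M$,
$$
M\cap\Pi^{-1}(O\times\Delta)=\emptyset.\tag{3.6}
$$

We claim that $\rho$ has constant sign on $\Pi^{-1}(P\times A)$. By (3.5), this set is the disjoint union of the open sets $U^+$ and $U^-$ on which $\rho>0$ and $\rho<0$. Suppose that both are nonempty. Then each is a branched covering of the connected set $P\times A$.

Fix $x_0\in P\times A$ and a linear form $\mu$ on $\mathbb C^N$ which separates the points of $\Pi^{-1}(x_0)$. Consider
$$
R(x,T)=\prod_{Z\in\Pi^{-1}(x),\ \rho(Z)>0}\big(T-\mu(Z)\big),\tag{3.7}
$$
where points are counted with their multiplicities. For $x\in P\times A$, this is a monic polynomial in $T$ with holomorphic coefficients. Let $O_0$ be a ball contained in $O$. By (3.6), the same formula defines a monic polynomial with holomorphic coefficients for $x\in O_0\times\Delta$.

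Expand a coefficient of $R$ on $P\times A$ in a Laurent series $\sum_jc_j(y)\sigma^j$. The $c_j$ are holomorphic in $P$. For $j<0$ they vanish on $O_0$, and hence on $P$. Thus the coefficients of $R$ extend holomorphically to $P\times\Delta$. (This is the classical argument of Hartogs.)

The function $R(\Pi(Z),\mu(Z))$ is now holomorphic on the connected set $U$. It vanishes on $U^+$, so it vanishes identically. But $U^-$ contains a point $Z$ with $\Pi(Z)=x_0$, and by the choice of $\mu$ the number $\mu(Z)$ is not a root of $R(x_0,\cdot)$. This contradiction proves the claim.

Replacing $\rho$ by $-\rho$ if necessary, we may assume that $\rho>0$ on $\Pi^{-1}(P\times A)$. Let $D=\{Z\in U:\rho(Z)<0\}$, so that
$$
\Pi(D)\cap(P\times A)=\emptyset.\tag{3.8}
$$
By (3.6), the set $D\cap\Pi^{-1}(O\times\Delta)$ is open and closed in $\Pi^{-1}(O\times\Delta)$. Since $\Pi$ is open and proper, its image is open and closed in $O\times\Delta$. If the image were nonempty, it would contain a whole disc $\{y\}\times\Delta$, contrary to (3.8). Hence $u\ge0$ on $D$.

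Finally, suppose that $f$ and $g$ vanish at a point of $D$. Since $\Pi$ is open, $D$ then contains points at which $f=0$ and $\operatorname{Im}g<0$. At such points $u<0$, which we have just excluded. ∎

*Proof of Theorem 2.3.* Let $D$ be the side given by Proposition 3.4, and $S$ the corresponding subspace from Lemma 3.1. Since $\dim S=k+1$ and $f$ has $k$ components, there is a curve $\gamma$ in $S\cap\{f=0\}$. Let $m$ be its order, and let $I$ be the interval of Lemma 3.1.

The curve meets $D$ arbitrarily close to $0$, and $X\cap D=\emptyset$. So $g\circ\gamma\not\equiv0$, and we may write $g(\gamma(t))=ct^j+\cdots$ with $c\ne0$ and $j\geq 1$.

On $\gamma$ we have $u=\operatorname{Im}g$. Since $u\ge0$ on $D$, it follows that $\operatorname{Im}(ce^{ij\theta})\ge0$ for every $\theta\in I$. The length of $I$ is therefore at most $\pi/j$, and so $j<2m$. If $dg(0)$ were zero, we would have $j\ge2m$. Hence $dg(0)\ne0$. ∎

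## §4. Proof of Theorem 2.2

Let $H=(F,G)$ be finite, and put $n'=N'-1$. By $(*)_k$, we may choose normal coordinates for $M'$ in which
$$
\rho'(Z',\bar Z')=-\operatorname{Im}w'+\sum_{j=1}^{n'}\epsilon'_j|z'_j|^2+O(3),\qquad \epsilon'_j=1\ \text{ for }j>k.\tag{4.1}
$$
We must show that $dG(0)\ne0$.

Let $\mathfrak m$ be the maximal ideal of $\mathbb C[\![Z]\!]$. Since $H$ is finite, there is $\nu\ge1$ such that $\mathfrak m^\nu$ lies in the ideal generated by the components of $H$. Denote by $\tilde H=(\tilde F,\tilde G)$, $\tilde\rho$, $\tilde\rho'$ and $\tilde a$ the Taylor polynomials of degree $3\nu$ of the series in (1.1.1).

Every monomial of degree $\nu$ is a polynomial combination of the components of $\tilde H$, up to a polynomial vanishing to order at least $\nu+1$. Hence $|Z|^\nu\le C|\tilde H(Z)|+C|Z|^{\nu+1}$ near $0$. With a new constant,
$$
|Z|^\nu\le C|\tilde H(Z)|\quad\text{near }0.\tag{4.2}
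$$

The equation $\tilde\rho(Z,\bar Z)=0$ defines near $0$ a real-analytic hypersurface $\tilde M$, whose Levi form at $0$ is that of $M$. By (1.1.1),
$$\tilde\rho'\big(\tilde H(Z),\overline{\tilde H(Z)}\big)=\tilde a(Z,\bar Z)\,\tilde\rho(Z,\bar Z)+O(|Z|^{3\nu+1}).$$
Together with (4.1) and (4.2), this gives
$$
\operatorname{Im}\tilde G=\sum_{j=1}^{n'}\epsilon'_j|\tilde F_j|^2+O(|\tilde H|^3)\quad\text{on }\tilde M.\tag{4.3}
$$

Now put
$$g=\tilde G+i\tilde G^2,\qquad f_j=\sqrt2\,\tilde F_j\quad(1\le j\le k),$$
with $f_j=0$ if $j>n'$. We have
$$\operatorname{Im}g=\operatorname{Im}\tilde G+|\tilde G|^2-2(\operatorname{Im}\tilde G)^2.$$
On $\tilde M$ the last term is $O(|\tilde H|^4)$, by (4.3). Since $2+\epsilon_j'\ge1$ for $j\le k$, and $\epsilon'_j=1$ for $j>k$, we obtain
$$
\operatorname{Im}g+\sum_{j=1}^k|f_j|^2\ \ge\ |\tilde H|^2-C'|\tilde H|^3\quad\text{on }\tilde M .
$$
By (4.2), the right side is positive at all points $Z\neq 0$ near $0$. Theorem 2.3, applied to $\tilde M$, gives $dg(0)\ne0$. As $dg(0)=dG(0)$, the theorem is proved. ∎

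## §5. Proof of Theorem 2.1

We begin with the step which uses the Segre mappings. It requires no assumption on $M'$.

**Proposition 5.1.** *Let $M$ be a Levi nondegenerate formal hypersurface, and $H$ a formal mapping sending $M$ into a formal hypersurface $M'$. Then $H$ is finite or transversally flat.*

*Proof.* Suppose that $H$ is not finite. By Lemma 1.1.3, there is a formal curve $\gamma\not\sim0$ with $H\circ\gamma\sim0$. Then also $\bar H\circ\bar\gamma\sim0$. Substituting $\zeta=\bar\gamma(t)$ in (1.2.3), and using (1.2.1) for $Q'$, we obtain
$$
G(v_\gamma(z,t))\sim Q'\big(F(v_\gamma(z,t)),0,0\big)\sim0 .
$$
By Proposition 1.2.5 and Lemma 1.1.4, $G\sim0$. ∎

*Proof of Theorem 2.1.* Let $H=(F,G)$ send $M$ into $M'$, and assume that $dG(0)=0$. We must show that $G\sim0$.

Take $\rho$ as in (1.2.2). Let $\mathcal V$ be the set of linear subspaces $V\subset\mathbb C^N$ of dimension $2k+1$ with the following two properties:

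- $V$ is not contained in $\{w=0\}$;
- the restriction of the Levi form to $V\cap\{w=0\}$ has $k$ positive and $k$ negative eigenvalues.

The set $\mathcal V$ is open in the Grassmannian, and it is nonempty by $(*)_k$.

For $V\in\mathcal V$, the restriction of $\rho$ defines a Levi nondegenerate formal hypersurface $M_V$ in $V$. The pair $M_V$, $M'$ satisfies $(*)_k$. The restriction $H|_V$ sends $M_V$ into $M'$ and is not CR transversal. By Theorem 2.2 it is not finite, and Proposition 5.1 gives $G|_V\sim0$.

Thus every homogeneous part of $G$ vanishes on the union of the subspaces $V\in\mathcal V$. This union has nonempty interior in $\mathbb C^N$, so $G\sim0$. ∎

## §6. Proofs of Theorems 1, 2, 4 and Corollary 5

*Proof of Theorem 2.* The formal hypersurfaces associated to $(M,p)$ and $(M',H(p))$ satisfy $(*)_\ell$. If $H$ is not CR transversal at $p$, Theorem 2.1 shows that the Taylor series at $p$ of the holomorphic function $Z\mapsto\rho'(H(Z),\overline{H(p)})$ vanishes. So this function vanishes near $p$. The last assertion follows from Theorem 2.2. ∎

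*Proof of Corollary 5.* By Theorem 2.1, the mapping is CR transversal. Lamel and Mir [LM] proved that every CR transversal formal mapping between real-analytic Levi nondegenerate hypersurfaces of the same signature is convergent. ∎

For Theorems 1 and 4 we have to examine mappings into a Segre variety. Let $M'$ be given by (0.1), and put $n'=N'-1$. The Segre variety of $M'$ at $0$ is $\{w'=0\}$, which we identify with $\mathbb C^{n'}$. Its intersection with $M'$ is the zero set of
$$
r(z',\bar z')=\langle z',z'\rangle_\ell+\sum_{i,j\ge2}\varphi_{ij}(z',\bar z',0).\tag{6.1}
$$
The origin is a nondegenerate critical point of $r$. Hence, near $0$, the set $\Sigma=\{z'\ne0:r=0\}$ is a real-analytic hypersurface in $\mathbb C^{n'}$.

We compute the Levi form of $\Sigma$ with the defining function $r$. Near $0$, the complex Hessian of $r$ has $n'-\ell$ positive eigenvalues. So the Levi form of $\Sigma$ has at least $n'-1-\ell$ positive eigenvalues.

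**Proposition 6.2.** *Assume that the Levi form of $\Sigma$ has at most $\ell-1$ negative eigenvalues at all points sufficiently close to $0$. Let $M$ be a smooth hypersurface whose Levi form at $p$ has at least $\ell$ eigenvalues of each sign, where $\ell\geq 1$. Then every germ of a holomorphic mapping $H:(M,p)\to(M',0)$ is CR transversal or totally degenerate at $p$.*

*Proof.* Suppose that $H=(F,G)$ is not CR transversal at $p$. By Theorem 2.1, $G\equiv0$. If also $F\equiv0$, then $H$ is totally degenerate, so we assume that $F\not\equiv0$.

Let $B$ be a small ball centered at $p$. The function
$$
K(Z,W)=r\big(F(Z),\overline{F(W)}\big)
$$
on $B\times B$ is holomorphic in $Z$ and antiholomorphic in $W$. The set $M_0=\{q\in M\cap B:F(q)\ne0\}$ is open in $M$. It is nonempty, since an open piece of a real hypersurface is a uniqueness set for holomorphic functions.

Let $q\in M_0$. Near $q$, the mapping $F$ sends $M$ into $\Sigma$. It cannot be CR transversal to $\Sigma$ at $q$. Indeed, by (1.1.2), a nonzero multiple of the Levi form of $M$ would then be a pullback of the Levi form of $\Sigma$. The former has at least $\ell$ negative eigenvalues, and the latter has at most $\ell-1$.

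The pair $(M,q)$, $(\Sigma,F(q))$ satisfies $(*)_\ell$. So Theorem 2.1 applies a second time, and shows that $K(\cdot,q)$ vanishes to infinite order at $q$. Hence $K(\cdot,q)\equiv0$ on $B$ for every $q\in M_0$.

Since $M_0$ is a uniqueness set in the variable $W$, we conclude that $K\equiv0$. Taking $W=Z$ and recalling that $G\equiv0$, we get $H(B)\subset M'$. ∎

*Proof of Theorem 1.* Suppose that $H$ is not CR transversal at some $p\in M$. After composing $H$ with an affine automorphism of $\mathbb H^{N'}_\ell$, we may assume that $H(p)=0$.

In this case $r=\langle z',z'\rangle_\ell$. The Levi form of $\Sigma$ at a null vector $v$ is the restriction of $\langle\cdot,\cdot\rangle_\ell$ to $v^\perp$, which has exactly $\ell-1$ negative eigenvalues. By Proposition 6.2, the function $-\operatorname{Im}G+\langle F,F\rangle_\ell$ vanishes near $p$. It is real-analytic on the connected set $U$, so it vanishes on $U$.

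If instead $H$ is CR transversal at every point, it is an immersion at every point of $M$, by (1.1.2). ∎

*Proof of Theorem 4.* Let $v$ be a null vector, normalized so that $v_l=1$ for some index $l$. We blow up the origin of $\mathbb C^{n'}$ by writing $z'=t\xi$, where $\xi_l=1$. By (6.1),
$$
r=|t|^2\hat r,\qquad \hat r(t,\xi)=\langle\xi,\xi\rangle_\ell+|t|^2\big(s(\xi)+O(|t|)\big),\tag{6.3}
$$
and $\hat r$ is real-analytic near $(0,v)$.

A null vector has at least two nonzero coordinates. So $\hat M=\{\hat r=0\}$ is a nonsingular hypersurface near $(0,v)$. Its complex tangent space at that point is the sum of the $t$-axis and the space $\{\eta\in v^\perp:\eta_l=0\}$, which is isomorphic to $v^\perp/\mathbb Cv$. By (6.3), its Levi form there is the direct sum of $s(v)|dt|^2$ and the form induced by $\langle\cdot,\cdot\rangle_\ell$ on $v^\perp/\mathbb Cv$. The latter has $\ell-1$ negative and $n'-\ell-1$ positive eigenvalues.

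(i) Consider any sequence of points of $\Sigma$ tending to $0$. After passing to a subsequence, their directions converge to that of a null vector $v$. In the chart above, the points then lie on $\hat M\cap\{t\ne0\}$ and tend to $(0,v)$.

Since $s(v)>0$, the Levi form of $\hat M$ near $(0,v)$ has exactly $\ell-1$ negative eigenvalues. The chart is biholomorphic where $t\ne0$, so the same holds for $\Sigma$ at all but finitely many points of the subsequence. Thus the hypothesis of Proposition 6.2 is satisfied, and (i) follows.

(ii) If $s(v)<0$, the Levi form of $\hat M$ at $(0,v)$ has $\ell$ negative and $n'-\ell-1$ positive eigenvalues. Since $N'\ge2\ell+2$, we have $n'-\ell-1\ge\ell$. So $\hat M\subset\mathbb C^{N'-1}$ is Levi nondegenerate of signature $\ell$ near $(0,v)$.

The mapping $H(t,\xi)=(t\xi,0)$ sends $\hat M$ into $M'$, and pulls the defining function of $M'$ back to $|t|^2\hat r$. At $(0,v)$ it is therefore neither CR transversal nor totally degenerate. ∎

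**Closing remark.** Theorem 4 leaves undecided the targets for which $s\ge0$ on the null cone with equality somewhere. Proposition 6.2 covers some of these, including the hyperquadrics. We do not know a necessary and sufficient condition in that borderline case. Theorem 2 applies to all such targets.
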